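# Every unirational variety is separably dominated by a smooth Fano variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of any characteristic $p>0$. We prove that every unirational variety over $k$, even one of general type, is separably dominated by a smooth Fano variety of Picard number one. We also prove that every infinitesimal group scheme is a quotient of the Nori fundamental group scheme of such a Fano variety. In every dimension $n\ge 3p-2$ we construct explicit smooth Fano varieties with $H^1(\mathcal O)\neq0$, with torsion line bundles, and without free rational curves. As applications we obtain Mori fibre spaces with smooth total space that have no section, or whose base is not log canonical. In characteristic two we obtain a Calabi–Yau threefold violating Kodaira vanishing.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$. A *Fano variety* is a smooth projective variety with ample anticanonical bundle. A group scheme is *infinitesimal* if it is finite and connected. Torsors are taken in the fppf topology.

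In characteristic zero, vanishing theorems imply that a Fano variety has $H^i(\mathcal O)=0$ for $i>0$, no torsion line bundles, and no nontrivial torsors under finite group schemes. Cascini and Tanaka [CT] showed that Kawamata–Viehweg vanishing fails on rational surfaces in every characteristic, and on a weak del Pezzo surface when $p=2$. The question behind such examples is which geometric consequences of vanishing survive. A related question of Kollár asks whether Fano varieties are separably rationally connected.

### Previous results

- Kawamata–Viehweg vanishing holds on log del Pezzo surfaces for $p>5$ [ABL].
- Kodaira vanishing fails on some Fano varieties, by Lauritzen–Rao [LR] for $p=2$ and Totaro [To] for all $p$. These examples are rational and have $H^i(\mathcal O)=0$ for $i>0$.
- Among varieties with $-K$ ample that are not smooth, Kollár [Ko1] found examples that are not separably uniruled. Maddock [Ma] found regular surfaces over imperfect fields with $H^1(\mathcal O)\ne0$.
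- In September 2026, Waldron and Witaszek [WW] constructed a Fano fourfold over $\overline{\mathbb F}_2$ with $h^1(\mathcal O)=1$ and no free rational curve. This was the first Fano variety with nonzero higher cohomology of $\mathcal O$, and it answered Kollár's question in characteristic two.

To my knowledge, both the vanishing of $H^i(\mathcal O)$ and Kollár's question have remained open in every odd characteristic.

### New results

We settle both questions in every characteristic. More generally, we show that Fano varieties realize inseparable phenomena prescribed in advance.

**Theorem A.** *Let $S$ be a unirational variety over $k$. For every sufficiently large $n$ there are a Fano $n$-fold $X$ of Picard number one and a separable dominant rational map $X\dashrightarrow S$. If $S$ has a purely inseparable unirational parametrization, the generic fibre can be taken geometrically integral.*

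For example, the Fermat surfaces of degree $p^e+1$ are unirational [SK]. So in every characteristic, Fano varieties separably dominate surfaces of general type with arbitrarily large geometric genus.

The Nori fundamental group scheme of a Fano variety is finite, by Antei–Biswas [AB]. The next theorem is a Fano analogue of the Godeaux–Serre construction.

**Theorem B.**

1. *Let $G$ be an infinitesimal group scheme. For every sufficiently large $n$ there are a Fano $n$-fold $X$ of Picard number one and a $G$-torsor $P\to X$ with $P$ integral. In particular, $G$ is a quotient of the Nori fundamental group scheme of $X$.*
2. *A finite commutative group scheme of $p$-power order embeds in the Picard scheme of some Fano variety if and only if it does not contain $\mu_p$.*

The simplest case of the construction can be computed completely.

**Theorem C.** *Let $b\ge2$ and $n\ge(b+1)p-2$. There is a Fano $n$-fold $X$ with an ample line bundle $A$ such that:*

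1. *$h^i(X,\mathcal O_X)=1$ for $0\le i<2b$, and $h^i(X,\mathcal O_X)=0$ for $i\geq 2b$;*
2. *$H^1(X,A^{-1})\ne0$;*
3. *$A^{p}$ is a subsheaf of $\Omega^1_X$, so $X$ has no free rational curve and is not separably uniruled;*
4. *$\operatorname{Pic}X\cong\mathbb ZA\oplus(\mathbb Z/p)^{n+1}$, and $-K_X\equiv(n+3-(b+1)p)A$.*

Taking $b=2$ gives every dimension $n\ge3p-2$. For property (2), linear growth in $p$ is necessary. Indeed, on a Fano $n$-fold satisfying (2), [Ko2, II.6.2] gives a rational curve of $A$-degree less than $2n/(p-1)$, so $p\le 2n$.

A *Mori fibre space* is a morphism $g\colon Z\to S$ of normal projective varieties with $g_*\mathcal O_Z=\mathcal O_S$, $\dim S<\dim Z$, $\rho(Z/S)=1$ and $-K_Z$ relatively ample.

**Corollary D.** *For every $p$ there are Mori fibre spaces $g\colon Z\to S$, with $Z$ a smooth Fano variety, of each of the following kinds.*

1. *$S=\mathbb P^1$, $\dim Z=3p-1$, and $g$ has two fibres of multiplicity $p$. In particular $g$ has no section.*
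2. *$S$ is a normal $\mathbb Q$-factorial surface that is not log canonical.*

By (1), the Graber–Harris–Starr theorem does not extend to Mori fibre spaces in any positive characteristic; compare the positive results in [dJS, BT]. Tanaka [Tan] constructed klt Mori fibre spaces in small characteristic with non-klt bases, and others with relative torsion line bundles.

Finally, Proposition 6.1 gives a Calabi–Yau threefold in characteristic two on which Kodaira vanishing fails. The existence of such a threefold is raised as an open question in [Tak].

### Method

We divide $\mathbb P^N$ by an infinitesimal equivalence relation that is flat outside a closed set $\Sigma$. Then we cut the quotient by hypersurfaces that avoid $\Sigma$, as in the Godeaux–Serre construction [Se]. We arrange that three quantities are bounded **independently of $N$**:

- the dimension of $\Sigma$;
- the loss in the anticanonical class on passing to the quotient;
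- the degree of hypersurfaces needed for Bertini's theorem on the quotient.

Since $-K_{\mathbb P^N}=\mathcal O(N+1)$, the result is Fano for large $N$.

Quotients by vector fields are a classical source of examples [Ek, Hi, Ma]. For $p=2$, the vector field of Section 5 is the one that [WW] use on a $(2,3)$ complete intersection. The complex and the subsheaf of $\Omega^1$ in that section extend theirs.

## 2. Slicing a quotient

We use Bertini's theorem in the following form [Jo, §6]. Let $V$ be a smooth irreducible variety, let $V\to\mathbb P^a$ be unramified, and let $c<\dim V$. Then the preimage of a general linear subspace of codimension $c$ is smooth and irreducible of dimension $\dim V-c$.

In this section $\Sigma\subset\mathbb P^N$ is closed of codimension at least two, $U=\mathbb P^N\setminus\Sigma$, and
$$\pi\colon U\to Y$$
is a finite flat universal homeomorphism of degree $q$ onto a smooth variety. Since $\operatorname{Pic}U=\mathbb Z$, we can write $\omega_{U/Y}\cong\mathcal O_U(-\kappa)$.

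Let $M$ be a line bundle on $Y$ with $\pi^*M\cong\mathcal O_U(d)$, where $d>0$. Then $W=H^0(Y,M)$ is a space of forms of degree $d$. We call $M$ *good of degree $d$* if $W$ has no base point on $\mathbb P^N$ and the morphism that it defines on $Y$ is unramified.

**Lemma 2.1.** *If $d$ is a positive multiple of $q$ and $d\ge\kappa+2q-1$, then there is a good line bundle of degree $d$.*

*Proof.* Since $Y$ is normal, $\mathcal O_U^q\subset\mathcal O_Y$. So the morphism $U\to\mathbb P^N$ given by the $d$-th powers of the coordinates factors through $Y$. Let $M$ be the pullback of $\mathcal O(1)$ to $Y$. Then $W$ contains these powers, so it has no base point on $\mathbb P^N$.

The trace map $\pi_*\omega_{U/Y}=(\pi_*\mathcal O_U)^\vee\to\mathcal O_Y$ is surjective. Twisting by $M$ gives a surjection
$$\pi_*\mathcal O_U(d-\kappa)\to M.$$
Let $Z\subset Y$ be a subscheme of length two. Then $\pi^{-1}Z$ has length $2q$, so it imposes independent conditions on forms of degree $d-\kappa\ge2q-1$. Hence the composite
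$$H^0(U,\mathcal O(d-\kappa))\to H^0(\pi^{-1}Z,\mathcal O(d-\kappa))\to H^0(Z,M)$$
is surjective. It factors through $W$, so $W$ separates tangent vectors. ∎

**Lemma 2.2.** *Let $M$ be good of degree $d$, and let $c\geq 1$ satisfy $\dim\Sigma<c\le N-3$. Then $c$ general elements of $W$ cut out a smooth projective variety $X\subset Y$ of dimension $N-c$ and Picard number one. Its preimage $\widetilde X$ is a complete intersection in $\mathbb P^N$, and*
$$\pi^*\omega_X\cong\mathcal O_{\widetilde X}(\kappa+cd-N-1).$$
*In particular, $X$ is Fano if $N+1>\kappa+cd$.*

*Proof.* By Bertini, $X$ is smooth and irreducible. Since $W$ has no base point and $c>\dim\Sigma$, the chosen forms define a complete intersection disjoint from $\Sigma$. This complete intersection is $\widetilde X$, so $X$ is proper.

Ampleness descends along the finite surjection $\widetilde X\to X$. Thus $M|_X$ is ample and $X$ is projective. The Grothendieck–Lefschetz theorem gives $\operatorname{Pic}\widetilde X=\mathbb Z\,\mathcal O(1)$; it holds for arbitrary complete intersections of dimension at least three [SGA2, XII.3.7]. Hence $\rho(X)=1$.

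The formula follows from adjunction and $\pi^*\omega_Y\cong\mathcal O_U(\kappa-N-1)$. ∎

## 3. Extending an inseparable equivalence relation

Let $L=k(u_1,\dots,u_m)$ be a rational function field. Let $k\subset K\subset L$, with $L/K$ purely inseparable of degree $q=p^s>1$. Put
$$D=L\otimes_KL,\qquad J=\ker(D\to L).$$

**Proposition 3.1.** *For each finite set $\Phi\subset J$ there is an integer $\kappa$ with the following property. Let $\nu\ge s+2$ and $N=m+\nu$, and write $E=k(\mathbb P^N)=L(v_1,\dots,v_\nu)$, where the $u_i$ and $v_i$ are affine coordinates.*

*Then there are a closed set $\Sigma\subset\mathbb P^N$ of dimension at most $m+s$ and a finite flat universal homeomorphism $\pi\colon U=\mathbb P^N\setminus\Sigma\to Y$ of degree $q$ onto a smooth variety, such that:*

*(a) $\omega_{U/Y}\cong\mathcal O_U(-\kappa)$;*

*(b) $F=k(Y)$ contains $K$, and $F\otimes_KL=E$;*

*(c) the images in $E\otimes_FE$ of the elements of $\Phi$ are regular functions on $U\times_YU$.*

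*Proof.* We first rescale the nilpotent coordinates of $D$, as in deformation to the normal cone, to get a finite flat scheme over $\mathbb P^N$. We then use the extra variables to embed it in $\mathbb P^N\times\mathbb P^N$ outside a small set.

**Step 1: a basis of $D$.** Choose a tower $K=K_0\subset\dots\subset K_s=L$, where $K_j=K_{j-1}(f_j)$ has degree $p$ over $K_{j-1}$. For $a\in L$, write $a$ for $a\otimes1$ and $a'$ for $1\otimes a$. Put $e_j=f_j'-f_j$.

The monomials $e^I$, for $I\in\{0,\dots,p-1\}^s$, form an $L$-basis of $D$. Those with $I\ne0$ form a basis of $J$. Since $f_j^p\in K_{j-1}$, we have
$$e_j^p=\sum_Ia_{jI}e^I,\qquad a_{jI}\in L,\tag{1}$$
where only nonzero $I$ supported in $\{1,\dots,j-1\}$ occur. Since $L^q\subset K$, every element of $J$ has $q$-th power zero.

Enlarge $\Phi$ so that it contains all the elements $u_i'-u_i$.

**Step 2: a finite flat model.** Use homogeneous coordinates with $u_i=w_i/w_0$ and $v_i=x_i/w_0$, and put
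$$T=k[w_0,\dots,w_m,x_1,\dots,x_\nu].$$
Choose a nonzero form $h\in k[w]$ divisible by $w_0$ that clears denominators. Precisely, we require $ha\in k[w]$ whenever $a$ is one of the $a_{jI}$, or a coefficient of an element of $\Phi$ in the basis $e^I$. Define
$$n_s=1,\qquad n_{j-1}=p(n_j+1)+1,\qquad t_j=w_0^{q-1}h^{qn_j},\qquad\tau_j=\deg t_j.$$
The $\tau_j$ are distinct positive integers, independent of $\nu$, and $q\mid\tau_j+1$. Since $t_j$ divides $h^{q(n_j+1)}$, we have
$$h\mid t_j\ \text{ for all }j,\qquad ht_j^p\mid t_i\ \text{ for }i<j.\tag{2}$$

Put $D_E=E\otimes_LD$. In the graded ring $D_E[w_0^{\pm1}]$, set $z_j=e_j/t_j$, an element of degree $-\tau_j$. Equation (1) becomes
$$z_j^p=\sum_Ia_{jI}\,t^It_j^{-p}\,z^I.$$
By (2), all the coefficients lie in $T$. Therefore
$$B:=T[z_1,\dots,z_s]=\bigoplus_ITz^I.$$
The ideal $\mathfrak b=(z_1,\dots,z_s)$ is nilpotent. By (2) again, $\Phi$ lies in the degree-zero part of $\mathfrak b$.

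The graded algebra $B$ defines a finite flat morphism $p_1\colon R\to\mathbb P^N$ with
$$\mathcal B:=p_{1*}\mathcal O_R=\bigoplus_I\mathcal O\Big(\sum_jI_j\tau_j\Big).\tag{3}$$
Its generic fibre is $\operatorname{Spec}D_E$, and the elements of $\Phi$ are regular functions on $R$.

**Step 3: the second projection.** Consider the following elements of degree one in $B$:
$$w_0'=w_0,\qquad w_i'=w_0u_i',\qquad x_i'=x_i+\sum_{j=1}^sx_i^{\tau_j+1}z_j.$$
They are congruent to the coordinates modulo $\mathfrak b$. Hence they define a morphism $p_2\colon R\to\mathbb P^N$. It agrees with $p_1$ on $R_{\rm red}$ and satisfies $p_2^*\mathcal O(1)\cong p_1^*\mathcal O(1)$.

Let $\Sigma$ be the locus where the $\nu\times(s+1)$ matrix with rows
$$(x_i,\ x_i^{\tau_1+1},\ \dots,\ x_i^{\tau_s+1})$$
has rank at most $s$. At a point of $\Sigma$, all the $x_i$ are roots of one nonzero polynomial $\lambda_0\xi+\sum_j\lambda_j\xi^{\tau_j+1}$. Each $[\lambda]\in\mathbb P^s$ allows only finitely many vectors $x$. So the affine cone over $\Sigma$ has dimension at most $(m+1)+s$, and $\dim\Sigma\le m+s$.

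From now on we restrict $R$ to $U=\mathbb P^N\setminus\Sigma$. We claim that $(p_1,p_2)\colon R\to U\times U$ is a closed immersion.

Fix a closed point $a\in U$ and homogeneous coordinates for it. The fibre $R_a=p_1^{-1}(a)$ is local, with maximal ideal generated by the $z_j$. A tangent vector to $R_a$ is therefore determined by its values $\zeta_j$ on the $z_j$. If $dp_2$ kills this vector, then there is $\lambda\in k$ with
$$\sum_jx_i(a)^{\tau_j+1}\zeta_j=\lambda\,x_i(a)\quad\text{for all }i.$$
Since $a\notin\Sigma$, all the $\zeta_j$ vanish. Thus $p_2$ embeds each fibre $R_a$. The morphism $(p_1,p_2)$ is finite, so the claim follows from Nakayama's lemma.

**Step 4: the generic fibre.** The morphism $p_2$ gives a homomorphism $E\to D_E$, written $a\mapsto a'$, which extends the one on $L$. It satisfies
$$v_i'=v_i+\sum_jc_{ij}e_j,\qquad c_{ij}=\frac{x_i^{\tau_j+1}}{(w_0h^{n_j})^q}\in E^q.$$
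Let $F=\{a\in E:a'=a\}$. This field contains $K$. It contains $E^q$, because $a'-a\in JD_E$ for all $a\in E$. By the displayed formula, it also contains the elements
$$v_i-\sum_jc_{ij}f_j.$$
Hence $F\otimes_KL\to E$ is surjective, and $[E:F]\le q$.

On the other hand, the map $E\otimes_FE\to D_E$ given by $a_1\otimes a_2\mapsto a_1a_2'$ is surjective, and $\dim_ED_E=q$. So $[E:F]=q$, and both maps are isomorphisms.

**Step 5: the quotient.** Since $p_1$ is flat, $R$ is the scheme-theoretic image of $\operatorname{Spec}(E\otimes_FE)\to U\times U$. Thus $R$ is reflexive and symmetric, and $p_2$ is also finite and flat.

The scheme $R\times_{p_2,U,p_1}R$ is flat over $U$, so its generic fibre is schematically dense. The composition map to $U\times U$ factors through $R$ on that fibre, hence everywhere. So $R$ is a finite flat equivalence relation.

Each equivalence class is topologically a point, so it lies in an affine open set. By [SGA3, V.4.1], the quotient $\pi\colon U\to Y$ exists as a scheme, $\pi$ is finite and flat of degree $q$, and $R=U\times_YU$. The map $\pi$ is a universal homeomorphism, and $Y$ is a variety with function field $F$. It is regular by faithfully flat descent, hence smooth. This proves (b) and (c).

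Finally, write $\omega_{U/Y}\cong\mathcal O_U(-\kappa)$. Duality and flat base change give, on $U$,
$$\mathcal B^\vee\cong\pi^*\pi_*\omega_{U/Y}\cong p_{1*}p_2^*\mathcal O(-\kappa)\cong\mathcal B(-\kappa).$$
By (3), $\deg\det\mathcal B=\tfrac12q(p-1)\sum_j\tau_j$. Taking determinants gives
$$\kappa=(p-1)\sum_j\tau_j,$$
which is independent of $\nu$. ∎

## 4. Proofs of Theorems A and B

Both theorems follow from one statement. Recall that a field extension $K'/K$ is *regular* if $K'\otimes_K\overline K$ is a domain.

**Theorem 4.1.** *Let $k\subset K\subset L=k(u_1,\dots,u_m)$, with $L/K$ purely inseparable. Let $G$ be an affine group scheme of finite type over $k$, and let $\mathcal T$ be a $G$-torsor over $K$ with $\mathcal T(L)\ne\emptyset$.*

*For every sufficiently large $n$ there is a Fano $n$-fold $X$ of Picard number one such that $k(X)$ is a regular extension of $K$ and $\mathcal T_{k(X)}$ extends to a $G$-torsor over $X$.*

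*Proof.* If $K=L$, take $X=\mathbb P^n$. Otherwise we use the notation of Section 3.

A point of $\mathcal T(L)$ describes $\mathcal T$ by a cocycle $\gamma\in G(D)$ that is the identity modulo $J$. Choose finitely many algebra generators of $\mathcal O(G)$ in the augmentation ideal. Let $\Phi\subset J$ be the set of their images under $\gamma$.

*Choice of constants.* Proposition 3.1 gives $\kappa$. Put $c=m+s+1$, and fix a multiple $d$ of $q$ with $d\ge\kappa+2q-1$. None of these numbers depends on $N$. Take any $n\ge3$ such that $N=n+c$ satisfies
$$N+1>\kappa+cd,\qquad \nu=N-m>c.$$
Let $\pi\colon U\to Y$ be given by Proposition 3.1, and let $W$ be given by Lemma 2.1. By Lemma 2.2, a general tuple $g\in W^c$ cuts out a Fano $n$-fold $X\subset Y$ of Picard number one.

*The torsor.* By (c), $\gamma$ extends to a morphism $U\times_YU\to G$. The cocycle identity holds on the generic fibre of $U\times_YU\times_YU$, hence everywhere by flatness. Descent gives a $G$-torsor $P_Y\to Y$. By (b), its generic fibre is $\mathcal T_F$.

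*The generic fibre.* Spread out (b). We obtain a model $S$ of $K$, dense open sets $V\subset\mathbb A^m$ and $Y^\circ\subset Y$, and surjective morphisms $V\to S$ and $Y^\circ\to S$, such that
$$V\times_SY^\circ=\pi^{-1}(Y^\circ)$$
is an open subscheme of $V\times\mathbb A^\nu$. After shrinking, $P_Y|_{Y^\circ}$ is pulled back from a torsor on $S$ with generic fibre $\mathcal T$. We make these choices before choosing $g$.

Each closed point $\sigma\in S$ lifts to a $k$-point of $V$. Hence the fibre $Y^\circ_\sigma$ is isomorphic to a nonempty open subset of $\mathbb A^\nu$. Since $\nu>c$, Bertini shows that $Y^\circ_\sigma\cap\{g=0\}$ is integral for general $g$.

The set of points $(\sigma,g)\in S\times W^c$ at which this scheme is geometrically integral is constructible [EGA, 9.7.7]. We have just shown that it is dense, so it contains a dense open set. Therefore, for general $g$, the morphism $X\cap Y^\circ\to S$ has geometrically integral generic fibre. Thus $k(X)/K$ is regular, and $P_Y|_X$ has generic fibre $\mathcal T_{k(X)}$. ∎

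*Proof of Theorem A.* Choose a finite extension $L/k(S)$ with $L$ rational. Let $K$ be the separable closure of $k(S)$ in $L$, and apply Theorem 4.1 with $G$ trivial. Both $k(X)/K$ and $K/k(S)$ are separable, so $k(X)/k(S)$ is separable. If $L/k(S)$ is purely inseparable, then $K=k(S)$ and the extension is regular. ∎

*Proof of Theorem B.* (1) Embed $G$ in some $\mathrm{GL}_a$. Put $L=k(\mathrm{GL}_a)$ and $K=k(\mathrm{GL}_a/G)$. Then $L$ is rational, $L/K$ is purely inseparable, and $\mathcal T=\operatorname{Spec}L$ is a $G$-torsor over $K$.

Theorem 4.1 gives a torsor $P\to X$ with generic fibre $\operatorname{Spec}(k(X)\otimes_KL)$. This ring is a field because $k(X)/K$ is regular. Since $P$ is flat over $X$, it is integral. A reduction to a proper subgroup scheme would be a proper closed subscheme of $P$ with the same support, which is impossible. So the homomorphism from the Nori fundamental group scheme to $G$ is surjective.

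(2) Let $H$ be finite and commutative of $p$-power order, with Cartier dual $H^D$. For every smooth projective variety $X$ there is an isomorphism
$$H^1(X,H^D)\cong\operatorname{Hom}(H,\mathbf{Pic}_X),$$
functorial in $H$ [Ra, 6.2.1].

Suppose that $\mu_p\not\subset H$. Then $H^D$ has no quotient $\mathbb Z/p$, so it is infinitesimal. The torsor from (1) has no reduction to a proper subgroup scheme. Hence the corresponding map $H\to\mathbf{Pic}_X$ factors through no proper quotient of $H$, and is injective.

Conversely, an inclusion $\mu_p\subset\mathbf{Pic}_X$ gives a connected étale $\mathbb Z/p$-cover of $X$. But Fano varieties are rationally chain connected [Ko2, V.2.13]. The étale fundamental group of a smooth projective rationally chain connected variety is finite of order prime to $p$ [CL]. So no such cover exists. ∎

## 5. Proof of Theorem C

Put $N=n+1$, $d=bp$ and $T=k[x_0,\dots,x_N]$. Consider the derivation
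$$\delta=\sum_{i=1}^Nx_i^2\frac{\partial}{\partial x_i}.$$
We have $\delta x_0=0$ and $\delta^jx_i=j!\,x_i^{j+1}$ for $i\ge1$, so $\delta^p=0$. The derivation induces maps $\delta\colon\mathcal O(j)\to\mathcal O(j+1)$ on $\mathbb P^N$.

Let $\Sigma$ be the set of points $[a]$ at which $a$ and $\delta(a)=(0,a_1^2,\dots,a_N^2)$ are linearly dependent. It consists of $[1:0:\dots:0]$ and the points with $a_0=0$ and all $a_i\in\{0,1\}$. In particular, it is finite. Put $U=\mathbb P^N\setminus\Sigma$.

### 5.1. The quotient

Fix $[a]\in U$. Choose linear forms $\ell_0,\dots,\ell_N$ dual to a basis beginning with $a,\delta(a)$. Let $\mathfrak n$ be the maximal ideal of the local ring of $\mathbb A^{N+1}$ at $a$. The vector field $\delta-\partial/\partial\ell_1$ vanishes at $a$. Hence
$$\delta^jg\equiv(\partial/\partial\ell_1)^jg\pmod{\mathfrak n^{e-j+1}}\qquad\text{for }g\in\mathfrak n^e,\ j\le e.\tag{4}$$

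Put
$$\theta=\delta^{p-2}(\ell_0^{3-2p}\ell_1^{p-1}),\qquad\epsilon=\delta\theta.$$
These have degrees $0$ and $1$, and $\delta\epsilon=0$. By (4), $\theta(a)=0$ and $\epsilon(a)=-1$. Near $[a]$, the derivation $\partial=\epsilon^{-1}\delta$ of $\mathcal O_U$ therefore satisfies $\partial^p=0$ and $\partial\theta=1$. By [Mat, Theorem 27.3], $\mathcal O_U$ is free near $[a]$ over
$$\mathcal O_Y:=\ker(\delta\colon\mathcal O_U\to\mathcal O_U(1)),$$
with basis $1,\theta,\dots,\theta^{p-1}$.

We obtain a finite flat universal homeomorphism $\pi\colon U\to Y$ of degree $p$, and $Y$ is smooth by flat descent. In the local trivializations $\epsilon^j$ of $\mathcal O(j)$, the operator $\delta$ is $d/d\theta$. This has three consequences.

- The sheaf $A=\ker(\delta\colon\mathcal O_U(1)\to\mathcal O_U(2))$ is a line bundle on $Y$ with $\pi^*A=\mathcal O_U(1)$. Moreover, $A^j$ is the kernel of $\delta$ on $\mathcal O_U(j)$.
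- The pairing $\pi_*\mathcal O_U\times\pi_*\mathcal O_U(1-p)\to\mathcal O_Y$ given by $(g_1,g_2)\mapsto\delta^{p-1}(g_1g_2)$ is perfect. Thus $\kappa=p-1$.
- For each $j$ there is a locally split exact sequence of $\mathcal O_Y$-modules
$$0\to A^j\to\pi_*\mathcal O(j)\xrightarrow{\delta}\pi_*\mathcal O(j+1)\xrightarrow{\delta^{p-1}}\pi_*\mathcal O(j+p)\xrightarrow{\delta}\cdots.\tag{5}$$

### 5.2. The hypersurface

We claim that $A^d$ is good. Its space of sections $W$ consists of the forms of degree $d$ killed by $\delta$. It contains the $d$-th powers of all linear forms, so it has no base point.

Let $\mathfrak m_U$ and $\mathfrak m_Y$ be the maximal ideals at $[a]$, and put $u=\ell_1/\ell_0$. Since $\partial u$ is a unit, $u$ generates the algebra $\mathcal O_U/\mathfrak m_Y\mathcal O_U=k[\theta]/(\theta^p)$. By Nakayama's lemma, the local ring of $U$ is obtained from that of $Y$ by adjoining the $p$-th root $u$ of $y:=u^p$. Consequently
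$$\mathfrak m_U/\mathfrak m_U^2=\mathfrak m_Y/(\mathfrak m_Y^2,y)\ \oplus\ ku.$$
For $2\le i\le N$, put
$$g_i=\delta^{p-1}\big(\ell_0^{d-2p+1}\ell_1^{p-1}\ell_i\big)\in W.$$
By (4), $g_i/\ell_0^d\equiv-\ell_i/\ell_0$ modulo $\mathfrak m_U^2$. Hence these $N-1$ functions, together with $y=\ell_0^{d-p}\ell_1^p/\ell_0^d$, generate $\mathfrak m_Y$. This proves the claim.

Apply Lemma 2.2 with $c=1$ and a general $f\in W$. We obtain a smooth projective $n$-fold $X$ with $\widetilde X=\{f=0\}$. We again write $A$ for its restriction to $X$. It is ample, and
$$-K_X\equiv(N+1-(p-1)-d)A=(n+3-(b+1)p)A.$$
So $X$ is Fano.

### 5.3. Cohomology

Put $\Lambda=k[\delta]/(\delta^p)$. For a graded $\Lambda$-module $M$, let $C_j(M)$ be the complex
$$M_j\xrightarrow{\delta}M_{j+1}\xrightarrow{\delta^{p-1}}M_{j+p}\xrightarrow{\delta}\cdots.$$
Its $i$-th term is $M_{j+r_i}$, where $r_{2i}=ip$ and $r_{2i+1}=ip+1$. If $M$ is free, this complex has no cohomology in positive degrees.

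Let $Q=T/(f)$. We have $\omega_{\widetilde X}=\mathcal O(d-N-1)$ with $d-N-1\le-2$. So $\mathcal O_{\widetilde X}(j)$ has no higher cohomology for $j\ge-1$. The sequence (5) stays exact on $X$, and therefore
$$H^i(X,A^j)=H^i(C_j(Q))\qquad(j\ge-1).$$

For $i\ge1$, the module $x_ik[x_i]$ is free over $\Lambda$, with basis $x_i^{1+ep}$ for $e\ge0$. The algebra $\Lambda$ is a Hopf algebra with $\delta$ primitive, so the tensor product of a free module with any module is free. The ideal $\mathfrak a=(x_1,\dots,x_N)$ is a direct sum of such tensor products, hence is free. The exact sequence
$$0\to\mathfrak a(-d)\xrightarrow{f}\mathfrak a\to\mathfrak a/f\mathfrak a\to0$$
then shows that $C_j(\mathfrak a/f\mathfrak a)$ has no cohomology in positive degrees.

Since $\widetilde X$ avoids $[1:0:\dots:0]$, the form $f$ does not lie in the prime ideal $\mathfrak a$. So there is an exact sequence
$$0\to\mathfrak a/f\mathfrak a\to Q\to k[x_0]/(x_0^d)\to0.$$
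The derivation acts by zero on the last term. We conclude that
$$H^i(X,A^j)\cong\big(k[x_0]/(x_0^{bp})\big)_{j+r_i}\qquad(i>0,\ j\ge-1).$$
Taking $j=0$ proves (1). Taking $j=-1$ and $i=1$ proves (2).

### 5.4. Differential forms

The local sections $\sigma=\theta/\epsilon$ of $\mathcal O_{\widetilde X}(-1)$ satisfy $\delta\sigma=1$. Any two of them differ by a section of $A^{-1}$, and each $\sigma^p$ is a section of $A^{-p}$.

The bundle $A^{-p}$ is the Frobenius pullback of $A^{-1}$. Its canonical connection $\nabla^{\rm can}$ kills exactly the $p$-th powers of sections of $A^{-1}$. So the forms $\nabla^{\rm can}(\sigma^p)$ glue to a section
$$\eta\in H^0(X,\Omega_X^1\otimes A^{-p}).$$
Suppose that $\eta=0$. Then each $\sigma^p$ equals $\beta^p$ for a unique local section $\beta$ of $A^{-1}$. The differences $\sigma-\beta$ glue to a nonzero section of $\mathcal O_{\widetilde X}(-1)$, which is impossible. Thus $\eta$ gives an inclusion $A^p\subset\Omega_X^1$.

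The free deformations of a free rational curve cover an open set [Ko2, II.3]. So if $X$ had a free rational curve, there would be a free $\varphi\colon\mathbb P^1\to X$ with $\varphi^*\eta\ne0$. But $\varphi^*A^p$ has positive degree, while all summands of $\varphi^*\Omega^1_X$ have degree at most zero. This proves (3).

### 5.5. The Picard group

Since $\operatorname{Pic}\widetilde X=\mathbb Z\,\pi^*A$, we have $\operatorname{Pic}X=\mathbb ZA\oplus\ker\pi^*$.

A line bundle $\mathcal N\in\ker\pi^*$ gives the operator $1\otimes\delta$ on $\pi^*\mathcal N\cong\mathcal O_{\widetilde X}$ and its twists. This operator has the form $\nabla=\delta+\ell$ with $\ell\in T_1$, and it satisfies $\nabla^p=0$. The form $\ell$ is independent of the trivialization and additive in $\mathcal N$. We recover $\mathcal N$ as $\ker\nabla$.

Conversely, every such $\nabla$ with $\nabla^p=0$ arises in this way, by Cartier descent. Indeed, $\theta$ and $\epsilon^{-1}\nabla$ locally satisfy the same relations as $\theta$ and $d/d\theta$. These relations present the matrix algebra $\mathcal End_{\mathcal O_X}(\pi_*\mathcal O_{\widetilde X})$. By Morita equivalence, $\ker\nabla$ is a line bundle whose pullback is $(\mathcal O_{\widetilde X},\nabla)$.

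For $\ell=\sum_ic_ix_i$, Jacobson's formula gives
$$\nabla^p=\ell^p+\delta^{p-1}\ell=c_0^px_0^p+\sum_{i=1}^N(c_i^p-c_i)x_i^p.$$
Since $p<d$, this vanishes on $\widetilde X$ exactly when $c_0=0$ and $c_1,\dots,c_N\in\mathbb F_p$. Hence $\ker\pi^*\cong(\mathbb Z/p)^{n+1}$. This proves (4) and completes the proof of Theorem C. ∎

## 6. Applications

*Proof of Corollary D(1).* Take $X$ of dimension $3p-2$ from Theorem C, and a line bundle $\mathcal N$ of order $p$ on it. Let
$$\psi\colon Z=\mathbb P(\mathcal O_X\oplus\mathcal N)\to X,$$
and let $D_0,D_\infty$ be the two disjoint sections given by the summands. Then $pD_0\sim pD_\infty$, but $D_0\not\sim D_\infty$. A function $t$ with divisor $pD_0-pD_\infty$ defines a morphism $g\colon Z\to\mathbb P^1$.

The map $(\psi,g)\colon Z\to X\times\mathbb P^1$ is Frobenius on each fibre over $X$. So it is a finite universal homeomorphism. The divisor $-K_Z\sim D_0+D_\infty-\psi^*K_X$ is $\mathbb Q$-linearly equivalent to the pullback of an ample $\mathbb Q$-divisor. Thus $Z$ is Fano, and $\rho(Z)=2$.

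The fibres of $g$ are connected. The function $t$ is not a $p$-th power, because $D_0\not\sim D_\infty$. Hence $g_*\mathcal O_Z=\mathcal O_{\mathbb P^1}$, and $g$ is a Mori fibre space. Its fibres over $0$ and $\infty$ are $pD_0$ and $pD_\infty$. So every curve in $Z$ has degree divisible by $p$ over $\mathbb P^1$. ∎

*Proof of Corollary D(2).* Let $q\ge4$ be a power of $p$. Let $G=\alpha_q$ act on $V=\mathbb P^1\times\mathbb P^1$ by $(y,z)\mapsto(y+\xi,z+\xi)$. The quotient $S=V/G$ is a normal $\mathbb Q$-factorial projective surface with $\rho(S)=2$. Take the $G$-torsor $P\to X$ from Theorem B, and put
$$g\colon Z=(P\times V)/G\longrightarrow S.$$

The variety $Z$ is a fibre product of two $\mathbb P^1$-bundles over $X$. So it is smooth, with $\rho(Z)=3$. The pullback of $-K_Z$ to the finite cover $P\times V$ is the sum of the pullbacks of $-K_X$ and $-K_V$, so $Z$ is Fano. Since $P$ is integral and proper, $H^0(P,\mathcal O_P)=k$, and hence $g_*\mathcal O_Z=\mathcal O_S$. Thus $g$ is a Mori fibre space.

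It remains to compute a discrepancy on $S$. Put $w=y-z$. Then $\mathbb A^2/G=\operatorname{Spec}k[w,y^q]$. Consider the form
$$\omega=dw\wedge d(y^q)=dw\wedge d(z^q)$$
on $S$, where differentials are taken in $k(S)$. Let $C_1$ and $C_2$ be the images of $\{y=\infty\}$ and $\{z=\infty\}$.

Along $C_1$, the function $1/w$ is a uniformizer both on $S$ and on $V$. The residue extension therefore has degree $q$, and the residue field of $C_1$ is $k(z^q)$. So $\omega$ has a double pole along $C_1$. By symmetry, $K_S=-2C_1-2C_2$.

Let $v$ be the order of vanishing at $(\infty,\infty)\in V$, restricted to $k(S)$. Again $1/w$ is a uniformizer. The residue field is $k((y/w)^q)$, and $v(C_1)=v(C_2)=1$. Since
$$\omega=-w^{q+2}\,d(1/w)\wedge d\big((y/w)^q\big),$$
the discrepancy of $v$ is $-(q+2)+4=2-q<-1$. So $S$ is not log canonical. ∎

**Proposition 6.1.** *If $p=2$, there is a smooth projective threefold $X$ of Picard number one with*
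$$\omega_X\cong\mathcal O_X,\qquad H^1(X,\mathcal O_X)=H^2(X,\mathcal O_X)=0,$$
*and an ample line bundle $A$ on $X$ with $H^1(X,A^{-1})\ne0$.*

*Proof.* Take $N=d=4$ and $\delta=\sum_{i=0}^4x_i^2\,\partial/\partial x_i$, so that $\Sigma=\mathbb P^4(\mathbb F_2)$. The arguments of 5.1 and 5.2 apply unchanged. They give a smooth projective threefold $X$ with $\rho(X)=1$ and $K_X\equiv0$.

Since $\omega_{\widetilde X}=\mathcal O(-1)$, the complex $C_0(Q)$ still computes $H^*(X,\mathcal O_X)$. Now $T$ is the direct sum of $k$ and a free $\Lambda$-module. From $0\to T(-4)\to T\to Q\to0$ we get, for $i>0$,
$$H^i(X,\mathcal O_X)\cong H^{i+1}\big(C_0(k(-4))\big).$$
This is $k$ for $i=3$ and zero otherwise. By Serre duality, the numerically trivial bundle $\omega_X$ has a section, so it is trivial.

Finally, (5) gives an exact sequence
$$0\to A^{-1}\to\pi_*\mathcal O_{\widetilde X}(-1)\to\mathcal O_X\to0.$$
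The middle term has no sections, so $H^1(X,A^{-1})\ne0$. ∎

**Remark.** The Fano varieties of Theorems A–C are homeomorphic to complete intersections. The method therefore does not decide whether every Fano variety has trivial étale fundamental group. Likewise, Corollary D(1) gives a *regular* variety over $k(t)$ with $-K$ ample and no rational point. It does not settle the corresponding question for varieties smooth over $k(t)$.
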